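\documentclass[12pt]{amsart}
\usepackage{fullpage,times,amssymb,amsmath}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\WW}{\mathbf{W}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\str}{str}

\begin{document}

\title{A Burnside formula for Severi degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cooper and Pandharipande wrote the Severi degrees of $\PP^1\times\PP^1$ in terms of an operator $\MM_S$ on Fock space. We diagonalize $\MM_S$. Its eigenvectors are sums over spanning forests, evaluated at the equilibria of a trigonometric Calogero--Moser system, and their norms are Hessians. We then identify the Frobenius algebra of Severi theory with the Jacobian ring of that system. The result is a single residue formula for the Severi degrees, in all genera and classes, of every rational or ruled surface.
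\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a nonsingular projective surface which is rational or ruled. The Severi problem for $S$ asks:

\vspace{8pt}
\noindent{\em What is the number of curves on $S$ of genus $g$ and class $\beta$ which contain $\int_\beta c_1(S)+g-1$ general points?}
\vspace{8pt}

\noindent The answers, taken in the sense of Gromov--Witten theory, are the Severi degrees of $S$. Recursive and combinatorial solutions are due to Caporaso and Harris \cite{CH} for $\PP^2$, Vakil \cite{Vak} for Hirzebruch surfaces, Brugall\'e \cite{Br} for del Pezzo surfaces, and Parker \cite{Pa} for all blow-ups of $\PP^2$.

Cooper and Pandharipande \cite{CP} showed that the partition function of $\PP^1\times\PP^1$ is a matrix element of $\exp(t\MM_S)$ for an explicit operator $\MM_S$. Their method also covers $\PP^2$ blown up in at most 3 points, and the product of an elliptic curve with $\PP^1$. It has been extended to refined counts for $h$-transverse polygons \cite{BG}, to Gromov--Witten and descendent invariants of Hirzebruch surfaces \cite{C,CJMR}, and to line bundles over an elliptic curve \cite{Bl}. These formulas leave the powers of the operator unevaluated. The eigenvalues of $\MM_S$ are found in \cite{CP} only when the genus parameter is $0$.

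In Hurwitz theory the corresponding operator is diagonalized by Schur functions, and Burnside's formula then solves the problem over every curve. We prove both steps for Severi degrees. Theorem \ref{T1} gives the eigenvalues, eigenvectors and norms of $\MM_S$, and so evaluates the main formula of \cite{CP}. Theorem \ref{T2} extends the evaluation to a base curve of any genus and to any number of blow-ups.

The method is a Bethe ansatz. For Gaudin models, the relation of norms to Hessians and residues is due to Varchenko \cite{Var} and to Mukhin, Tarasov and Varchenko \cite{MTV}, and our norm calculation adapts the idea of \cite{Var}. For Bethe vectors in curve counting, see \cite{AO}. The geometry rests on the work of Wilson \cite{W} and of Felder and Veselov \cite{FV}.

\section{Hurwitz theory}

Let $H^\bullet_{g,d}$ count possibly disconnected genus $g$, degree $d$ covers of a curve of genus $\gamma$, with $n$ fixed simple branch points. Burnside's formula is
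\[
\sum_g H^\bullet_{g,d}\,u^{g-1}\frac{t^n}{n!}
=u^{d(\gamma-1)}\sum_{|\lambda|=d}\Big(\prod_{\square\in\lambda}\mathrm{hook}(\square)^2\Big)^{\gamma-1}e^{t\sqrt u\,c(\lambda)},
\]
where $c(\lambda)$ is the sum of the contents of $\lambda$.

The sum has a mechanical meaning. Wilson's Calogero--Moser space is
\[
\cC^{\rm rat}_d=\{(\Xi,\Theta,\mathbf i,\mathbf j)\ :\ [\Xi,\Theta]+1=\mathbf i\,\mathbf j\}/GL_d,
\]
where $\Xi,\Theta$ are $d\times d$ matrices, $\mathbf i$ is a column and $\mathbf j$ is a row. The equation is submersive, the action is free, and $\cC^{\rm rat}_d$ is an irreducible affine symplectic manifold of dimension $2d$ \cite{W}. For $\omega\neq0$, the Hamiltonian $\tr(\omega\Theta^2-\Xi^2)$ generates, up to scale, a maximal torus of the group $SL_2$ acting on $(\Xi,\Theta)$. The fixed points are isolated and indexed by the partitions of $d$ \cite{W,FV}. They are therefore nondegenerate critical points. The Hessian at $\lambda$ is proportional to $\prod\mathrm{hook}(\square)^2$ \cite{FV}. So Burnside's formula is a sum over equilibria, weighted by a power of the Hessian.

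\section{Severi theory}

As in \cite{CP}, we define
\[
N^\bullet_{g,\beta}=\int_{[\overline M^\bullet_{g,n}(S,\beta)]^{vir}}\prod_{i=1}^n\mathrm{ev}_i^*(\mathrm{pt}),\qquad n=\int_\beta c_1(S)+g-1 .
\]
Domains may be disconnected, but no connected component is contracted.

Let $C$ be a nonsingular projective curve of genus $\gamma$, and let $S$ be the blow-up of $C\times\PP^1$ at $r\ge0$ points. We assign the variable $Q_1$ to the class of $C\times\mathrm{pt}$, the variable $Q_2$ to the class of $\mathrm{pt}\times\PP^1$, and $E_1,\dots,E_r$ to the exceptional classes. Let $\mathbf Q^\beta$ be the monomial of $\beta$, and let
\[
\mathsf Z^S=1+\sum_{g\in\mathbb Z}\ \sum_{\beta\ne0}N^\bullet_{g,\beta}\,u^{g-1}\frac{t^n}{n!}\,\mathbf Q^\beta .
\]

\section{Fock space}

The Fock space of \cite{CP} is the polynomial ring $\cF=\C[a_k,b_k:k\geq1]$, where $a_k=\alpha_{-k}[1]$ and $b_k=k\,\alpha_{-k}[\pp]$ in their notation. Both variables have energy $k$. The subspace $\cF_d$ of energy $d$ has a basis indexed by pairs of partitions of total size $d$. The inner product is bilinear, $\langle1|1\rangle=1$, and the adjoints of $a_k$ and $b_k$ are $u^{-1}k^2\partial_{b_k}$ and $u^{-1}k^2\partial_{a_k}$. Define $h_k$ and $\mathfrak h_k$ by
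\begin{equation}\label{hk}
1+u\sum_{k>0}h_kz^k=\exp\Big(u\sum_{k>0}a_kz^k\Big),\qquad
1+\sum_{k>0}\mathfrak h_kz^k=\exp\Big(\sum_{k>0}k^2z^k\partial_{b_k}\Big).
\end{equation}
The self-adjoint operator of Cooper and Pandharipande is
\[
\MM_S(u,Q)=\sum_{k>0}b_k\partial_{a_k}+Q\sum_{k>0}h_k\mathfrak h_k .
\]
With $\vv_d=a_1^d/d!$, their main theorem \cite[Theorem 1]{CP} states
\begin{equation}\label{CPthm}
\mathsf Z^{\PP^1\times\PP^1}=e^{tQ_2/u}\sum_{d\ge0}Q_1^d\,\big\langle \vv_d\,\big|\,e^{t\MM_S(u,Q_2)}\,\vv_d\big\rangle .
\end{equation}

\section{$\PP^1\times\PP^1$}

Let $u,Q\in\C^*$. The trigonometric Calogero--Moser space is
\[
\cC=\{(X,Y,\mathbf i,\mathbf j)\ :\ Y\in GL_d,\ \ X-YXY^{-1}+1=\mathbf i\,\mathbf j\}/GL_d .
\]
It is an open subset of $\cC_d^{\rm rat}$ via $(\Xi,\Theta)=(XY^{-1},Y)$. Consider the function
\[
\WW=\tr\big(Y+QY^{-1}\big)-\frac u2\tr X^2 .
\]
A point is {\em regular} if the eigenvalues $y_i=e^{\theta_i}$ of $Y$ are distinct. There, the $\theta_i$ and the diagonal entries $p_i$ of $X$ in an eigenbasis of $Y$ are Darboux coordinates, and
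\[
\WW=W-\frac u2\sum_ip_i^2,\qquad W=\sum_i\Big(y_i+\frac Q{y_i}\Big)+u\sum_{i<l}\frac{y_iy_l}{(y_i-y_l)^2}.
\]

Let $J_d$ be the ring of functions on the critical scheme of $\WW$. We will see that $J_d$ has finite dimension. Let $\Hess\in J_d$ be $(-u)^{-d}$ times the Hessian determinant of $\WW$, and let $\Res_d:J_d\to\C$ be $(-u)^d$ times the total Grothendieck residue, both computed in local Darboux coordinates. At a regular critical point, $\Hess=\det(\partial_i\partial_lW)$, where $\partial_i=\partial/\partial\theta_i$. If all critical points $x$ are nondegenerate, then
\[
\Res_d(f)=\sum_x\frac{f(x)}{\Hess(x)} .
\]

For $B\subset I=\{1,\dots,d\}$, let $y(B)=\sum_{i\in B}y_i$ and $\bar y(B)=\sum_{i\in B}y_i^{-1}$. Let
\[
T(B)=\sum_{\text{spanning trees on }B}\ \prod_{\text{edges }il}\frac{y_iy_l}{(y_i-y_l)^2}.
\]
The {\em forest vector} is the following sum over the set partitions $\pi$ of $I$:
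\begin{equation}\label{psi}
\psi=\sum_\pi\prod_{B\in\pi}T(B)\,\big(b_{|B|}+y(B)\,h_{|B|}\big).
\end{equation}
Although $\psi$ has poles where eigenvalues collide, Proposition \ref{extend} below gives it a canonical value on the whole critical scheme. Thus $\psi\in\cF_d\otimes J_d$.

\begin{Theorem}\label{T1}
For all $u,Q\in\C^*$, the map $\Phi(f)=u^d\langle f|\psi\rangle$ is a linear isomorphism $\cF_d\to J_d$, and
\[
\Phi(\vv_d)=1,\qquad\Phi(\MM_Sf)=\tr Y\cdot\Phi(f),\qquad\langle f|f'\rangle=u^{-d}\Res_d\big(\Phi(f)\Phi(f')\big).
\]
Consequently, with $Q=Q_2$,
\[
\mathsf Z^{\PP^1\times\PP^1}=e^{tQ_2/u}\sum_{d\ge0}Q_1^d\,u^{-d}\Res_d\big(e^{t\tr Y}\big).
\]
For generic $(u,Q)$, all critical points $x$ are nondegenerate. The vectors $\psi(x)$ then form an orthogonal eigenbasis for $\MM_S$, with eigenvalues $\tr Y(x)$ and norms $u^{-d}\Hess(x)$.
\end{Theorem}

For example, let $d=2$ and $\lambda=\tr Y$. Four critical points have
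\[
y_1y_2=Q,\qquad(\lambda^2-4Q)^2=Qu\lambda,\qquad\Hess=3\lambda^2+4Q .
\]
The fifth has $y=(\sqrt Q,-\sqrt Q)$ and $\Hess=-4Q$. We find
\[
\sum_n\frac{\Res_2(\lambda^n)}{z^{n+1}}=\frac1{z(z^2-4Q)}+\frac{Qu}{(z^2-4Q)^3}+\frac{Q^2u^2z}{(z^2-4Q)^5}+\cdots .
\]
The second term gives the familiar counts $1,12,96$ of rational curves of bidegrees $(2,1)$, $(2,2)$, $(2,3)$. The quartic is irreducible, so $\MM_S$ is not diagonalizable over $\C(u,\sqrt Q)$.

\section{Proof of Theorem \ref{T1}}

\subsection{Overview}
Three identities for $T(B)$ show that $\psi$ is an eigenvector of the right norm at each regular critical point. To reach the other critical points, we vary the potential $y+Q/y$ and prove that $\psi$ is holomorphic on the total critical space.

We carry along a deformation which simplifies the poles and is needed again for Theorem \ref{T2}. Let
\[
q=e^\eta,\qquad\zeta=q^{1/2}-q^{-1/2},\qquad\kappa=\zeta^2,\qquad[k]=(q^{k/2}-q^{-k/2})/\zeta .
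\]
We allow $u$ and $Q$ to depend holomorphically on $\eta$. Put
\[
G_{il}=\frac{y_iy_l}{(y_i-qy_l)(y_i-q^{-1}y_l)},\qquad
\Delta_{il}=1+\kappa G_{il}=\frac{(y_i-y_l)^2}{(y_i-qy_l)(y_i-q^{-1}y_l)},
\]
\[
g_{il}=\frac1\kappa\,\partial_i\log\Delta_{il}=\frac1\kappa\sum_{c\in\{1,q,q^{-1}\}}\frac{\chi_c\,y_i}{y_i-cy_l},\qquad\chi_1=2,\quad\chi_{q^{\pm1}}=-1 .
\]
Then $g_{il}=-g_{li}$. We write $g(A,B)=\sum_{i\in A,\,l\in B}g_{il}$. We deform $T$ to
\[
T(B)=\kappa^{1-|B|}\sum_{\text{connected simple graphs on }B}\ \prod_{\text{edges }il}\kappa\,G_{il},
\]
and define $\psi$ by \eqref{psi}. Finally, let
\[
\MM_{q,m}(u,Q)=\sum_{k>0}\big(b_k\partial_{a_k}+mk\,b_k\partial_{b_k}\big)+Q\sum_{k>0}h_k\mathfrak h_k,
\]
with $k^2$ replaced by $[k]^2$ in \eqref{hk}. All these are holomorphic at $\eta=0$. We have $\MM_{1,0}=\MM_S$, and $\MM_{q,0}$ is, up to normalization, the refined operator of \cite{BG}.

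\subsection{Admissible functions}
Let $D=\prod_{i<l}(y_i-qy_l)(y_i-q^{-1}y_l)$. A function $f=N/D$ is {\em admissible} if $N$ is a symmetric Laurent polynomial in $y$, with coefficients meromorphic in $\eta$, which vanishes on the two {\em wheels}
\[
y_1=y_2=q^{\pm1}y_3 .
\]
Let $\cA$ be the set of admissible functions whose coefficients are holomorphic at $\eta=0$.

By M\"obius inversion, $T(B)$ is a linear combination of products $\prod_{A\in\pi}\prod_{i<l\in A}\Delta_{il}$ over set partitions $\pi$ of $B$. Each such product either contains $(y_1-y_2)^2$ or lacks one of the two poles through a wheel. Hence every symmetric combination of products $\prod_{B\in\pi}T(B)$, with Laurent polynomial coefficients, is admissible.

A {\em $k$-string} with center $x$ is the sequence $q^{j-(k+1)/2}x$, $1\le j\le k$. Put $y_{j+1}=qe^{\delta_j}y_j$, and let $\str(f)$ be the limit of $\delta_1\cdots\delta_{d-1}f$ at the $d$-string with center $x$. Only graphs containing the path $1,2,\dots,d$ contribute to $\str(T(I))$, so
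\begin{equation}\label{strT}
\str\big(T(I)\big)=\frac1{(\zeta[2])^{d-1}}\prod_{s=2}^{d-1}\Big(\frac{[s]^2}{[s-1][s+1]}\Big)^{d-s}=\frac{\zeta^{1-d}}{[d]},
\qquad\str\big(y(I)T(I)\big)=\zeta^{1-d}x .
\end{equation}

Call $f$ {\em small} if, when any proper nonempty subset of the variables is scaled by $s$, we have $f=O(1)$ as $s\to\infty$ and $f=O(s)$ as $s\to0$. The next argument is of a kind familiar from shuffle algebras \cite{FS,N}.

\begin{Lemma}\label{rigid}
A small admissible function $f$ with $\str(f)=0$ vanishes.
\end{Lemma}

\begin{proof}
Take $q$ generic and suppose $f\ne0$. Let $N_k$ be the restriction of $N$ to $(y_1,\dots,y_k)=(x,qx,\dots,q^{k-1}x)$. Choose $k$ maximal with $N_k\ne0$. Then $k<d$. Let $f_k$ be the same restriction of $f\prod_{j<k}(1-qy_j/y_{j+1})$.

As a function of $x\in\C^*$, the denominator of $f_k$ vanishes only at $q^jx=y_l$ with $l>k$ and $-1\le j\le k$. The order is the size of $\{j-1,j+1\}\cap\{0,\dots,k-1\}$. For $j=-1$ or $j=k$, the numerator vanishes because $N_{k+1}=0$. For the other $j$ of positive order, the point lies on a wheel. If the order is $2$, the point lies on two wheels whose tangent spaces span the hyperplane $dy_l=dy_{j+1}$. Then $dN$ is a multiple of $dy_l-dy_{j+1}$, and so is zero by symmetry.

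Therefore $f_k$ is a Laurent polynomial in $x$. Smallness for the subset $\{1,\dots,k\}$ is a bound on the exponents of $s$ in $N$, and so passes to $f_k$. Thus $f_k$ is bounded at $x=\infty$ and vanishes at $x=0$. So $f_k=0$, a contradiction.
\end{proof}

\subsection{Three identities}
For a second set of variables $w$, let
\begin{equation}\label{edge}
e_{il}(y,w)=\frac{g_{il}(y)+g_{il}(w)}{y_iw_i-y_lw_l}=-\frac1\kappa\sum_c\frac{\chi_c\,c}{(y_i-cy_l)(w_l-cw_i)} .
\end{equation}
We write $T_w$ for $T$ in the variables $w$. The first identity below is the Toda equation for a multi-soliton tau function.

\begin{Proposition}\label{ident}
For $d\geq 1$, and for $0<j<d$ in \eqref{Ib},
\begin{align}
\sum_\pi\prod_{B\in\pi}[\,|B|\,]^2\,T(B)&=y(I)\,\bar y(I)\,T(I),\label{Ia}\\
\sum_{I=A\sqcup B,\ |B|=j}y(A)\,T(A)\,T(B)\,g(A,B)&=-y(I)\,T(I),\label{Ib}\\
\prod_iy_iw_i\sum_{\sigma\in S_d}\ \sum_{\text{\rm trees on }I}\ \prod_{\text{\rm edges }il}e_{il}(y,\sigma w)&=y(I)\,T(I)\cdot w(I)\,T_w(I).\label{Ic}
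\end{align}
\end{Proposition}

\begin{proof}
We apply Lemma \ref{rigid} to the difference of the two sides.

\smallskip\noindent
{\em Identity \eqref{Ia}.} Both sides are admissible with $\str=\zeta^{1-d}[d]$. Scale a proper nonempty subset $A$ by $s\to\infty$. The leading graphs have a single edge from $A$ to $A^c$, so
\[
T(I)=s^{-1}\bar y(A)\,y(A^c)\,T(A)\,T(A^c)+O(s^{-2}).
\]
Each side of \eqref{Ia} therefore tends to the product of its values for $A$ and $A^c$. By induction the difference tends to $0$, and by homogeneity the same holds as $s\to0$.

\smallskip
The left sides of \eqref{Ib} and \eqref{Ic} are symmetric in $y$ with at most simple poles, so they have no pole along $y_i=y_l$. They are invariant under $q\mapsto q^{-1}$, so we need check only one wheel. Put $(x_1,x_2,x_3)=(y_1,y_2,qy_3)$ and $x_{il}=x_i-x_l$. The wheel condition says that the expansion in the $x_{il}$ has no term of degree $-2$.

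\smallskip\noindent
{\em Identity \eqref{Ib}.} Degree $-2$ occurs only if one of $A,B$ contains $3$ and exactly one of $1,2$. Pair each such summand with its image under the transposition $(12)$. The leading terms add up to a multiple of
\[
\frac1{x_{13}}\Big(\frac2{x_{21}}-\frac1{x_{23}}\Big)+\frac1{x_{23}}\Big(\frac2{x_{12}}-\frac1{x_{13}}\Big)=0 .
\]
Both sides are small, since they are sums over connected graphs and $G_{il},g_{il}$ vanish at $y_i/y_l=0,\infty$. Only two summands on the left contribute to $\str$: the set $A$ is the top or the bottom segment of the string. By \eqref{strT} they give
\[
\kappa^{-1}\zeta^{2-d}[j]^{-1}\big(-q^{j/2}+q^{-j/2}\big)x=-\zeta^{1-d}x .
\]

\smallskip\noindent
{\em Identity \eqref{Ic}.} Degree $-2$ comes from trees with two edges inside $\{1,2,3\}$. For fixed $\sigma$, say the identity, their sum is $e_{12}e_{13}+e_{12}e_{23}+e_{13}e_{23}$ times a regular factor. On the wheel, that factor is symmetric in $w_1,w_2$. With $(z_1,z_2,z_3)=(w_1,w_2,w_3/q)$, the leading term is a multiple of
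\[
\frac1{x_{13}x_{23}z_{13}z_{23}}-\frac2{x_{12}z_{12}}\Big(\frac1{x_{13}z_{13}}+\frac1{x_{23}z_{23}}\Big).
\]
This expression is odd under $z_1\leftrightarrow z_2$, so it cancels in the sum over $\sigma$.

For a proper nonempty subset $A$, a tree has at least $|A|$ edges meeting $A$ and at most $|A|-1$ edges inside $A$. So the left side is small in $y$. Only the path $1,\dots,d$ contributes to $\str$, which equals $\zeta^{1-d}x\,K(w)$ with
\[
K(w)=\zeta^{1-d}q^{(d-1)/2}\prod_iw_i\sum_\sigma\prod_{j<d}\frac1{w_{\sigma(j)}-qw_{\sigma(j+1)}} .
\]
Hence the left side is $y(I)T(I)K(w)$. No summand of $K$ has both poles through a wheel, so $K$ is admissible. It is small by the same count of edges, and $\str(K)=\zeta^{1-d}x$. Thus $K=w(I)T_w(I)$.
\end{proof}

\subsection{Bethe vectors}
Let $\cV$ be the affine space of potentials $V(\theta)$, taken up to constants, with derivative
\[
V'=y-\frac Qy+\sum_{|a|\le3d}v_ay^a,\qquad y=e^\theta .
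\]
Let $V_m=y+Q/y+m\theta\in\cV$. The {\em Bethe equations} for $V$ are $\partial_iW_V=0$, where
\[
W_V=\sum_iV(y_i)+\frac u\kappa\sum_{i<l}\log\Delta_{il},\qquad\partial_iW_V=V'(y_i)+u\sum_{l\ne i}g_{il}.
\]
A solution is always required to satisfy $y_i\ne y_l,\,qy_l$ for $i\ne l$. Let $\psi_A$ be the vector \eqref{psi} for the index set $A$.

\begin{Proposition}\label{offshell}
We have
\[
\Big(\MM_{q,m}-\sum_i(y_i+m)\Big)\psi=-\sum_{\emptyset\ne B\subset I}\Big(\sum_{i\in B}\partial_iW_{V_m}\Big)\,y(B)\,T(B)\,h_{|B|}\,\psi_{B^c} .
\]
\end{Proposition}

\begin{proof}
Write $\sum'F_B$ for $\sum_{B\neq\emptyset}y(B)T(B)F_B\,\psi_{B^c}$, and let $k=|B|$. The derivation $\sum b_j\partial_{a_j}$ sends $h_k$ to $b_k+u\sum_{0<j<k}b_jh_{k-j}$. The operator $\mathfrak h_k$ removes a collection of factors $b$ of total energy $k$, and \eqref{Ia} sums over such collections with union $B$. Hence
\[
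\MM_{q,m}\psi=md\,\psi+{\sum}'\Big(b_k+u\sum_{0<j<k}b_jh_{k-j}+\big(Q\bar y(B)-mk\big)h_k\Big).
\]
Also $y(I)\psi=\sum'(b_k+y(B)h_k)$. It remains to show
\[
{\sum}'g(B,B^c)\,h_k=-{\sum}'\sum_{0<j<k}b_jh_{k-j}.
\]
Split $g(B,B^c)$ according to the blocks $B'$ in $\psi_{B^c}$. The terms in which $B'$ carries the factor $h_{|B'|}$ cancel, because $g(B,B')$ is antisymmetric. The terms in which $B'$ carries $b_{|B'|}$ are summed by \eqref{Ib}.
\end{proof}

For the norms, consider the Laurent polynomial $\rho(y,w)=\big(V'(y)-V'(Q/w)\big)/(yw-Q)$. Define a matrix $L(y,w)$ and a function $\mathfrak B_V$ by
\[
L_{ii}=\rho(y_i,w_i)+u\sum_{l\ne i}e_{il},\qquad L_{il}=-u\,e_{il},\qquad
\mathfrak B_V(y,w)=\prod_iy_iw_i\sum_{\sigma\in S_d}\det L(y,\sigma w).
\]

\begin{Proposition}\label{bez}
\begin{enumerate}
\item[(i)] $\mathfrak B_V$ is a finite sum of products $f(y)f'(w)$, with $f,f'\in\cA$ and with coefficients polynomial in the $v_a$.
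\item[(ii)] If $y,y'$ solve the Bethe equations for $V$, then $\mathfrak B_V(y,Q/y')$ equals $\det(\partial_i\partial_lW_V)(y)$ when $y'$ is a permutation of $y$, and $0$ otherwise.
\item[(iii)] At $q=1$, we have $\mathfrak B_{V_0}(y,w)=u^d\langle\psi(y)|\psi(w)\rangle$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By the matrix-forest theorem, $\det L$ is a sum over rooted forests, with weight $\rho$ on roots and $ue_{il}$ on edges. The wheel calculation for \eqref{Ic} applies unchanged, so $\mathfrak B_V$ is admissible in $y$, and likewise in $w$. It has no pole at $\eta=0$. In bounded degree, the numerators of $\cA$ form a saturated submodule, hence a direct summand, of a free module over $\C\{\eta\}$. This proves (i).

By \eqref{edge}, $L(y,w)$ sends the vector $(y_iw_i-Q)_i$ to $\partial W_V(y)-\partial W_V(Q/w)$. For two solutions, $\det L(y,Q/\sigma y')$ therefore vanishes unless $y=\sigma y'$. Differentiating the same relation shows that $QL(y,Q/y)$ is the Hessian matrix. This proves (ii).

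For (iii), let $\epsilon_i$ be commuting variables with $\epsilon_i^2=0$, and let $\epsilon^B=\prod_{i\in B}\epsilon_i$. Then $\psi$ is the coefficient of $\epsilon^I$ in $\exp\sum_B\epsilon^BT(B)(b_{|B|}+y(B)h_{|B|})$. The inner product satisfies
\begin{equation}\label{coh}
\big\langle e^{\sum c_kb_k}F(a_k)\,\big|\,e^{\sum c'_kb_k}F'(a_k)\big\rangle=F(k^2c'_k/u)\,F'(k^2c_k/u).
\end{equation}
By \eqref{Ia}, substituting $a_k=u^{-1}k^2\sum_{|B|=k}\epsilon^BT(B)$ turns $h_k$ into $u^{-1}\sum_{|B|=k}\epsilon^By(B)\bar y(B)T(B)$. So $u^d\langle\psi(y)|\psi(w)\rangle$ is the sum, over pairs of set partitions of $I$ with a size-preserving bijection $B\mapsto B'$ of their blocks, of
\[
\prod_Bu^{|B|-1}\big(\bar y(B)+\bar w(B')\big)\,y(B)T(B)\,w(B')T_w(B').
\]
For $V_0$ we have $\rho=1/y+1/w$. Applying \eqref{Ic} to each tree of a forest gives the same sum for $\mathfrak B_{V_0}$.
\end{proof}

\subsection{The critical locus}
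In this subsection $q=1$. Let $\WW_V=\tr V(Y)-\frac u2\tr X^2$, and let $\cX_0\subset\cC\times\cV$ be the critical scheme of $\WW_V$ relative to $\cV$.

\begin{Lemma}\label{chart}
Let $\Omega_j\subset\C$ be small discs with disjoint images under $\exp$, and let $\sum k_j=d$. The open set of $\cC$ where $Y$ has $k_j$ eigenvalues in $\exp(\Omega_j)$ is isomorphic to the open set of $\prod_j\cC^{\rm rat}_{k_j}$ where $\Theta_j$ has spectrum in $\Omega_j$. In this chart, $\WW_V+\frac u2\sum_j\tr\Xi_j^2$ is a holomorphic function of the characteristic polynomials of the $\Theta_j$.
\end{Lemma}

\begin{proof}
Let $Y=\bigoplus e^{\Theta_j}$, and concatenate the $\mathbf i_j$ and the $\mathbf j_j$. Take the diagonal blocks of $X$ to be
\[
\Xi_j+\varphi(\mathrm{ad}\,\Theta_j)(\mathbf i_j\mathbf j_j)-\tfrac12,\qquad\varphi(z)=\frac1{1-e^z}+\frac1z .
\]
They satisfy the equation of $\cC$, which determines the other blocks uniquely. The construction is reversible and preserves the coordinates $(\theta_i,p_i)$, where $p_i$ is now a diagonal entry of $\Xi_j$. With $\theta_{il}=\theta_i-\theta_l$, we have $\tr\Xi_j^2=\sum p_i^2-2\sum_{i<l}\theta_{il}^{-2}$. The last claim follows because $G_{il}-\theta_{il}^{-2}$ is holomorphic at $\theta_{il}=0$.
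\end{proof}

\begin{Lemma}\label{embed}
Every algebraic function on $\cC$ agrees on $\cX_0$ with a symmetric Laurent polynomial in $y$ whose coefficients are polynomial in $u^{\pm1}$, $Q$ and the $v_a$.
\end{Lemma}

\begin{proof}
Filter $\C[\cC]$ by degree in $p$. The associated graded ring is $\C[p,y^{\pm1}]^{S_d}$: this is the PBW theorem for the spherical Cherednik algebra $\C[\cC^{\rm rat}_d]$ \cite{EG}, with $\det Y$ inverted. The Poisson bracket of $\WW_V$ with $f$ vanishes on $\cX_0$, and acts on leading terms by $\pm u\sum p_i\partial_i$. So the leading ideal of $\cX_0$ contains $\sum_ip_i^ky_i^a$ for $k>0$ and $a\ne0$. By the Cayley--Hamilton relation for $Y$, it also contains these sums for $a=0$. They generate all elements of positive degree, and we conclude by induction on the degree.
\end{proof}

For a point of $\cX_0$, define
\[
U(\theta)=V(\theta)+u\sum_{l=1}^d\frac{e^\theta y_l}{(e^\theta-y_l)^2}.
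\]
At an eigenvalue $e^{\theta_0}$ of multiplicity $k$, expand $U(\theta_0+z)=uk/z^2+\sum_{j\ge0}U_jz^j$.

\begin{Lemma}\label{kdv}
At every eigenvalue, $U_1=0$. If $k>1$, then also $U_3=0$.
\end{Lemma}

\begin{proof}
Let $R(\theta)=U(\theta)-uk/(\theta-\theta_0)^2$. Apply Lemma \ref{chart} with one disc for each distinct eigenvalue. At our point, the differential of $\WW_V$ along the factor $\cC_k^{\rm rat}$ equals that of $\tr R(\Theta)-\frac u2\tr\Xi^2$. So the Hamiltonian vector field $\xi$ of the latter function vanishes there.

Keep $R$ fixed, and at nearby points of $\cC^{\rm rat}_k$ put $U=R+u\sum_{l=1}^k(\theta-\theta_l)^{-2}$. At a pole of multiplicity $k'$, the residues of $U^2$ and $4U^3+u(U')^2$ are
\begin{equation}\label{resid}
2uk'U_1\qquad\text{and}\qquad12u^2k'(k'-1)U_3+24uk'U_0U_1 .
\end{equation}
Suppose the $\theta_i$ are distinct, and let $A_i=\sum_{l\neq i}\theta_{il}^{-2}$. The Laurent coefficients at $\theta_i$ are $U_0^i=R(\theta_i)+uA_i$ and $U_1^i=R'(\theta_i)+u\partial_iA_i$. The residue theorem in the case $R=0$ gives $\sum A_i\partial_iA_i=0$. We have
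\[
\xi(\theta_i)=-up_i,\qquad\xi(p_i)=-U_1^i,\qquad\xi(\tr\Xi^3)=-3\tr\big(\Xi^2R'(\Theta)\big)=-3\sum_i(p_i^2-A_i)R'(\theta_i).
\]
Combining these and integrating around all the $\theta_i$, we obtain
\[
\frac1{2\pi i}\oint U^2=-2u\,\xi(\tr\Xi),\qquad
\frac1{2\pi i}\oint\big(4U^3+u(U')^2\big)=-24u\,\xi\Big(\tr\Xi R(\Theta)-\frac u3\tr\Xi^3\Big).
\]
Both identities extend by continuity to our point, where the right sides vanish. Now apply \eqref{resid} with $k'=k$.
\end{proof}

\begin{Proposition}\label{locus}
The scheme $\cX_0$ is a reduced local complete intersection of dimension $\dim\cV$, and its regular points are dense. Outside a subset of codimension $2$, the matrix $Y$ has at most one multiple eigenvalue, and its multiplicity is $3$.
\end{Proposition}

\begin{proof}
By Lemma \ref{embed}, a point of $\cX_0$ is determined by $V$ and the spectrum of $Y$. For a fixed spectrum, the coefficients $U_1,U_3,U_5$ at the distinct eigenvalues are independent affine functions on $\cV$. Hence the regular locus, defined by $p=0$ and the Bethe equations, is smooth of dimension $\dim\cV$. By Lemma \ref{kdv}, its complement has smaller dimension. Since $\cX_0$ is locally cut out by $2d$ equations, the first claim follows.

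Duistermaat and Gr\"unbaum \cite[Proposition 3.3]{DG} proved that all solutions of $\phi''=(2U/u-\mu)\phi$ are meromorphic at $\theta_0$, for all $\mu$, if and only if
\[
2k=\nu(\nu+1)\ \text{ for an integer }\nu>0,\qquad U_1=U_3=\dots=U_{2\nu-1}=0 .
\]
This condition holds at regular points. Trivial monodromy around a small circle persists in a limit, and the limiting singularity is a regular singularity. So the condition holds on all of $\cX_0$. An eigenvalue contributes one parameter and $\nu$ equations, so a stratum has codimension at least $\sum(\nu-1)$.
\end{proof}

\subsection{Collisions}
We now restore $q$. Deform the equation of $\cC$ to $qX-YXY^{-1}+1=\mathbf i\,\mathbf j$. Near any point of $\cC$, the quotients form a smooth family over the $\eta$-line. With $Z=1+(q-1)X$, the function
\[
\WW_V=\tr V(Y)+\frac u\kappa\tr(\log Z-Z+1)
\]
is holomorphic and has its earlier value at $\eta=0$. Call a point regular if $y_i\ne y_l,\,qy_l$ for $i\neq l$. There, $Z_{il}=(q-1)\mathbf i_i\mathbf j_l\,y_l/(qy_l-y_i)$, and Cauchy's formula gives $\det Z=\prod Z_{ii}\prod_{i<l}\Delta_{il}$. Up to a constant,
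\[
\WW_V=W_V+\frac u\kappa\sum_i(\log Z_{ii}-Z_{ii}+1).
\]
So the regular critical points are again given by $p=0$ and the Bethe equations. Let $\cX$ be the critical space relative to $(\eta,V)$, viewed as a germ along $\cX_0$.

\begin{Proposition}\label{extend}
Every $f\in\cA$ extends uniquely from the regular locus to a holomorphic function on $\cX$.
\end{Proposition}

\begin{proof}
By Proposition \ref{locus}, $\cX$ is a local complete intersection of dimension $\dim\cV+1$, and its regular points are dense. Its regular locus is smooth, so $\cX$ is reduced. Write $f=N/D$. The locus $\Sigma$ where $f$ is not holomorphic is the support of $N$ in $\mathcal O_\cX/(D)$. This ring is Cohen--Macaulay, so $\Sigma$ is empty or of pure codimension $1$. If $\Sigma$ meets $\cX_0$, then by Proposition \ref{locus} it contains a point of $\cX_0$ with one triple eigenvalue and no other multiple eigenvalue. We work near such a point.

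Let $\theta_1,\theta_2,\theta_3$ be the colliding coordinates, measured from their mean. Let $s_j=\theta_1^j+\theta_2^j+\theta_3^j$ and $\varrho=s_2-2\eta^2/3$. Up to a unit, $D$ equals
\[
D_3=\prod_{i<l\le3}(\theta_{il}^2-\eta^2)=\tfrac12s_2^3-3s_3^2-\tfrac94\eta^2\varrho^2 .
\]
The ideal $(\varrho,D_3)=(\varrho,\,s_3^2-4\eta^6/81)$ is radical and defines the two wheels. So it contains $N$, and $f$ is holomorphic wherever $\varrho/D_3$ is.

The Bethe equations express
\[
F_i=\sum_{l\le3,\ l\ne i}\frac1{\theta_{il}(\theta_{il}^2-\eta^2)},\qquad i=1,2,3,
\]
as holomorphic functions of $(\theta,\eta,V)$, equivariantly for $S_3$. Hence the two symmetric combinations
\[
\sum_i\theta_iF_i=\frac94(s_2-2\eta^2)\frac \varrho{D_3},\qquad\sum_i\theta_i^2F_i=-\frac92\,s_3\frac \varrho{D_3}
\]
are holomorphic on $\cX$. Thus $\Sigma$ lies in the locus $s_2=2\eta^2$, $s_3=0$, where $(\theta_1,\theta_2,\theta_3)=(-\eta,0,\eta)$ up to order. For $\eta\ne0$, solutions of the Bethe equations cannot approach this locus, since $F_1$ would be unbounded. So $\Sigma$ lies in the non-regular part of $\cX_0$, which has codimension $2$ in $\cX$. This is a contradiction.
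\end{proof}

Restricting to $\eta=0$ and $V=V_0$ assigns to $f\in\cA$ a function on the critical scheme of $\WW$. By Proposition \ref{locus}, it depends only on $f|_{q=1}$. This defines $\psi\in\cF_d\otimes J_d$.

\subsection{Proof of the Theorem}

\noindent{\em Finiteness.}
Take $q=1$ and $V=V_0$. Consider a sequence of critical points, with $(u,Q)$ in a compact subset of $(\C^*)^2$, along which $y_1$ tends to $0$ or $\infty$. We may assume that every ratio $y_l/y_1$ converges in $\PP^1$. Let $A=\{l:y_l/y_1\to1\}$. Summing the equations $U_1=0$ over $A$ gives
\[
y(A)-Q\bar y(A)+u\,g(A,A^c)=0 .
\]
The last term is bounded and the rest is unbounded, which is impossible. By Lemma \ref{embed}, the critical scheme is therefore proper over $(\C^*)^2$. It is affine and locally cut out by $2d$ equations, so it is finite and flat. Hence $\dim J_d$ is finite and constant.

\smallskip\noindent{\em Small $u$.}
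Put $u=\varepsilon^4$. For $d=d_++d_-$, apply Lemma \ref{chart} with discs around $\log(\pm\sqrt Q)$, and substitute $\Theta_\pm=\log(\pm\sqrt Q)+\varepsilon\Theta'_\pm$ and $\Xi_\pm=\varepsilon^{-1}\Xi'_\pm$. Up to a constant,
\[
\varepsilon^{-2}\WW=\sum_\pm\tr\Big(\pm\sqrt Q\,(\Theta_\pm')^2-\tfrac12(\Xi_\pm')^2\Big)+O(\varepsilon^2),
\]
locally uniformly. By Section 2 and the implicit function theorem, every pair of partitions of total size $d$ gives a nondegenerate critical point for small $\varepsilon$. These are distinct, so $\dim J_d\ge\dim\cF_d$.

The involution $\iota(X,Y)=(-X,QY^{-1})$ preserves $\WW$. In the chart it acts by $-1\in SL_2$, which lies in every maximal torus. So $\iota$ fixes each of these critical points.

\smallskip\noindent{\em The operator.}
On the regular locus of $\cX$, with $m=v_0$, Proposition \ref{offshell} reads
\begin{equation}\label{eig}
(\MM_{q,m}-\tr Y-md)\,\psi=\sum_{a\ne0}v_a\sum_B\Big(\sum_{i\in B}y_i^a\Big)y(B)\,T(B)\,h_{|B|}\,\psi_{B^c}.
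\end{equation}
The sums over $B$ have coefficients in $\cA$. By Proposition \ref{extend}, equation \eqref{eig} holds on $\cX$. In particular, $\MM_S\psi=\tr Y\cdot\psi$ in $\cF_d\otimes J_d$. Self-adjointness gives $\Phi(\MM_Sf)=\tr Y\cdot\Phi(f)$. The coefficient of $b_1^d$ in $\psi$ is $1$, so $\Phi(\vv_d)=1$.

\smallskip\noindent{\em The inner product.}
A neighborhood in $\cX_0$ of the fiber over $V_0$ is finite and flat over a ball in $\cV$. By Proposition \ref{locus}, its general fiber consists of regular nondegenerate critical points. The set $\cA$ is stable under $y\mapsto Q/y$, so by Proposition \ref{bez}(i) we can write $\mathfrak B_V(y,Q/y')=\sum_jf_j(y)f'_j(y')$ with $f_j,f_j'$ holomorphic on $\cX_0$. For any function $\phi$ on $\cC$, Proposition \ref{bez}(ii) gives
\[
\phi=\sum_jf_j\,\Res_V(f'_j\,\phi)
\]
on the general fiber, where $\Res_V$ is the residue for $\WW_V$ on the fiber. Grothendieck residues vary holomorphically in families \cite[Chapter 5]{GH}, and $\cX_0$ is reduced. So the identity holds on the whole neighborhood, and therefore in $J_d$. By Proposition \ref{bez}(iii), it becomes
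\[
\phi=\Phi\big(\Res_d(\phi\cdot\iota^*\psi)\big).
\]

Thus $\Phi$ is surjective, and hence bijective by the dimension bound. For small $u$, the critical points constructed above are then all the critical points. So the critical points are nondegenerate for generic $(u,Q)$. Also $\iota^*$ is the identity on $J_d$ for small $u$, and by flatness for all $(u,Q)$. Hence $f'=\Res_d(\Phi(f')\psi)$ for every $f'\in\cF_d$. Pairing with $f$ gives the formula for the inner product. The remaining claims follow from this and \eqref{CPthm}. \qed

\section{Other surfaces}

\subsection{Overview}
In the general formula, each handle of the base contributes a Hessian and each blow-up contributes a characteristic polynomial.

\begin{Theorem}\label{T2}
Let $S$ be the blow-up of $C\times\PP^1$ at $r\ge0$ points, where $C$ has genus $\gamma\ge0$. With $Q=Q_2$,
\[
\mathsf Z^S=e^{tQ_2/u}\prod_{j=1}^re^{(E_j+Q_2/E_j)/u}\cdot\sum_{d\ge0}Q_1^d\,u^{d(\gamma-1)}\,
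\Res_d\Big(\Hess^\gamma\,e^{t\tr Y}\prod_{j=1}^r\det\big(1+Y/E_j\big)\Big).
\]
\end{Theorem}

Every rational or ruled surface has a blow-up which is deformation equivalent to such an $S$. The connected Severi degrees are the coefficients of $\log\mathsf Z$, and they are unchanged when a class is pulled back to a blow-up \cite{Hu}. So Theorem \ref{T2} determines the Severi degrees of every rational or ruled surface, including $\PP^2$.

As a check, let $\gamma=2$ and $r=0$. The example in Section 5 gives $N^\bullet_{3,(2,1)}=60$. This equals $15\cdot\frac12\cdot2^3$, the contribution of the $15$ connected \'etale double covers of $C$, each having $2^3$ virtual maps of degree $1$ to $\PP^1$.

The main step is to show that $\Phi$ respects products. This would be formal if $\MM_S$ were known to have simple spectrum. We prove instead that $\MM_{q,m}$ does, and we realize $\MM_{q,m}$ geometrically.

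\subsection{Degeneration}
Consider the invariants without point conditions of the surfaces $C\times\PP^1$, relative to fibers over points of $C$, in degree $d$ over $C$. By the degeneration formula \cite{Li}, they form a two-dimensional topological field theory, as in \cite{BP}. The tube and cap are computed in \cite[Section 6]{CP}. So $\cF_d$, with its inner product, is a commutative Frobenius algebra with unit $\vv_d$. The product $\star$ is given by $\PP^1\times\PP^1$ relative to three fibers. By the dimension constraint, its structure constants are Laurent polynomials in $u$ and $Q$.

The cap containing one blown-up point is computed in \cite[Section 7]{CP}. In our variables it is
\[
e^{(E+Q/E)/u}\sum_d\mathsf w_d(E),\qquad\sum_d\mathsf w_d(E)=\exp\Big(a_1+\sum_{k>0}\frac{(-1)^{k-1}}{k^3E^k}\,b_k\Big),\qquad \mathsf w_d(E)\in\cF_d .
\]
Let $\mathsf H=\sum_if_i\star f^i$, for dual bases $f_i,f^i$ of $\cF_d$, be the handle element. Degenerate $C$ so that the handles, blow-ups and point conditions all lie on separate pieces. Apart from the exponential prefactors in Theorem \ref{T2}, the coefficient of $Q_1^d$ in $\mathsf Z^S$ is then
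\begin{equation}\label{tqft}
\big\langle\vv_d\ \big|\ e^{t\MM_S}\big(\mathsf H^{\star\gamma}\star\mathsf w_d(E_1)\star\dots\star\mathsf w_d(E_r)\big)\big\rangle .
\end{equation}

\subsection{Simple spectrum}

\begin{Proposition}\label{simple}
For generic $(q,m,u,Q)$, the eigenvalues of $\MM_{q,m}$ on $\cF_d$ are distinct.
\end{Proposition}

\begin{proof}
Fix generic $q$ and $m$, and let $\tau=u/\kappa$ be small. We first construct solutions of the Bethe equations for $V_m$.

The sum of $V_m'$ over a $k$-string with center $x$ is $[k](x-Q/x)+km$. It has two zeros $x_k^\pm$, at which
\[
\omega_k^\pm:=[k](x+Q/x)=\pm\sqrt{\mathfrak d_k},\qquad\mathfrak d_k=k^2m^2+4Q[k]^2 .
\]
Call two different types $(k,\pm)$ and $(l,\pm)$ {\em resonant} if the ratio of their centers is an integer power of $q^{1/2}$. As $Q\to0$, the centers behave as $-km/[k]$ and $Q[k]/(km)$. So there is no resonance for generic $Q$. In particular, for $0<j<k$, the sum $f^\pm_{k,j}$ of $V'_m$ over the first $j$ points of the string at $x_k^\pm$ is nonzero.

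Choose multiplicities $n_k^\pm\ge0$ with $\sum k(n_k^++n_k^-)=d$. There are $\dim\cF_d$ choices. Take $n_k^\pm$ strings $\alpha$ of type $(k,\pm)$ and perturb them:
\[
y_{\alpha,1}=q^{(1-k)/2}x_k^\pm e^{\sqrt\tau z_\alpha},\qquad y_{\alpha,j+1}=qe^{\tau\nu_{\alpha,j}}y_{\alpha,j}.
\]
The sum of the first $j<k$ equations of the string $\alpha$, and the sum of all $k$ divided by $\sqrt\tau$, read
\[
f^\pm_{k,j}+\frac1{\nu_{\alpha,j}}=O(\sqrt\tau),\qquad
\omega_k^\pm z_\alpha+\sum_{\beta}\frac2{z_\alpha-z_\beta}=O(\sqrt\tau),
\]
where $\beta$ runs over the other strings of the same type. At $\tau=0$, we can take the $z_\alpha$ to be $\sqrt{-2/\omega_k^\pm}$ times the zeros of a Hermite polynomial. This solution is nondegenerate, as the Hermite zeros are a critical point of $\frac12\sum z_\alpha^2-\sum_{\alpha<\beta}\log|z_\alpha-z_\beta|$, whose Hessian is positive definite. So it deforms to a solution holomorphic in $\sqrt\tau$ and locally holomorphic in $Q$.

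By Proposition \ref{offshell}, we obtain an eigenvalue $\lambda=\sum(y_i+m)=\sum Q/y_i$. It is $Q\partial_Q$ of the critical value of $W_{V_m}$. Expanding that value gives
\[
\lambda=\frac{md}2+\frac12\sum_k(n_k^+-n_k^-)\sqrt{\mathfrak d_k}+\tau\,Q\partial_Q\log\Pi+O(\tau^{3/2}),
\]
\[
\Pi=\prod_{k,\pm}\Big((\omega_k^\pm)^{-\binom{n_k^\pm}2}\prod_{0<j<k}(f_{k,j}^\pm)^{n_k^\pm}\Big)\cdot\prod_{\{\alpha,\beta\}}\ \prod_{i\in\alpha,\,l\in\beta}\Delta_{il}.
\]
The last product is over pairs of unperturbed strings of different types.

Suppose two choices $n\ne n'$ give the same function $\lambda$. The $\sqrt{\mathfrak d_k}$ have distinct branch points, so the differences $n_k^+-n_k^-$ agree for all $k$. Moreover $\Pi/\Pi'$ is independent of $Q$. Let $k$ be the least length at which $n$ and $n'$ differ. We continue analytically to the value of $Q$ where $\mathfrak d_k=0$ and compare orders of vanishing.

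At that value, $x_k^+=x_k^-$, and the ratios $x_l^\pm/x_k^+$ are the roots of
\[
\mu+\mu^{-1}=\frac{2l[k]}{k[l]} .
\]
As $q\to\infty$, the roots tend to $\pm\sqrt{-1}$ for $l>k$, and behave as $(2lq^{(k-l)/2}/k)^{\pm1}$ for $l<k$. Roots for different $l$ are distinct. So for generic $q$, no type of length $l>k$ is resonant with any type. Length $k$ is resonant with length $l<k$ only if $k=2l$. In that case the short string becomes one half of the long string, and $\prod\Delta_{ij}$ has a zero: its numerator has order $2l$ in the displacement and its denominator has order $2l-1$. For two strings of types $(k,+)$ and $(k,-)$, the product is a unit times $(x_k^+-x_k^-)^2$, so it has order $1$ in $\mathfrak d_k$. The $f_{k,j}^\pm$ have no poles. The order of $\Pi$ in $\mathfrak d_k$ is therefore
\[
n_k^+n_k^--\frac12\binom{n_k^+}2-\frac12\binom{n_k^-}2+c^+n_k^++c^-n_k^-+c^0,
\]
where $c^\pm\ge0$ and $c^0$ depend only on the multiplicities of lengths less than $k$. This expression strictly increases when $n_k^+$ and $n_k^-$ both increase by $1$. So $\Pi/\Pi'$ is not constant, a contradiction.
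\end{proof}

\subsection{Hodge classes}
We deform the relative theory in two ways. First, let $\C^*$ act on the fiber $\PP^1$, and let $\pp$ be the equivariant class of a fixed point, with $\pp^2=m\pp$. Second, insert the class $\sum_j(\eta^2/u)^j\lambda_j$, where the $\lambda_j$ are the Chern classes of the Hodge bundle. This class is multiplicative under gluing, so the degeneration formula still holds \cite{Bo,BP}. Put $\sigma_k=\sinh(k\eta/2)/(k\eta/2)$.

\begin{Lemma}\label{hodge}
In the variables $a_k=\sigma_k\sigma_1^{-2}\alpha_{-k}[1]$ and $b_k=k\sigma_k\sigma_1^{-2}\alpha_{-k}[\pp]$, the operator of the tube with one insertion of $\mathrm{pt}\times\pp$ is $\MM_{q,m}(\sigma_1^2u,\sigma_1^2Q)$ plus a scalar.
\end{Lemma}

\begin{proof}
Consider a connected domain of genus $g$ and degree $b$ over the fiber. Suppose it has $n\le1$ point insertions, $e$ relative parts weighted by $1$, and the insertion $\lambda_j$, so $j\le g$. The integral is a polynomial in $m$. It vanishes unless the degree of the integrand is at least the virtual dimension, that is, unless
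\[
2b+(g-j)+e\le1+n .
\]

If $b>0$, then $b=n=1$, $j=g$ and $e=0$, and the integral is independent of $m$. Bousseau \cite{Bo} computed these integrals. For relative profiles $\mu$ and $\nu$, with all contact points fixed and one interior point condition,
\[
\sum_{g\ge0}\eta^{2g}\int\lambda_g=\prod_i\sigma_{\mu_i}\prod_i\sigma_{\nu_i}.
\]
So each $\alpha_{\pm k}[1]$ in the $Q$-term of $\MM_S$ is multiplied by $\sigma_k$. In the new variables, $\sigma_k\alpha_{-k}[1]=\sigma_1^2a_k$ and $\sigma_k\alpha_k[1]=[k]^2\partial_{b_k}$. This gives the stated $Q$-term. Empty profiles give the scalar.

If $b=0$, localize on the fiber and remove the point class of the base by the divisor equation. What remains is the level $(0,0)$ tube of the local theory of curves, to which only the totally ramified genus $0$ covers contribute \cite[Section 6]{BP}. Unmarked components therefore act as the identity. A marked component of degree $k$ multiplies the cohomology weight of a part by $k\pp$. This gives $\sum_k(b_k\partial_{a_k}+mk\,b_k\partial_{b_k})$.
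\end{proof}

\subsection{Proof of Theorem \ref{T2}}
For fixed $d$, both \eqref{tqft} and the residue are holomorphic in $(u,Q)\in(\C^*)^2$. So we may take $(u,Q)$ generic. Let $\MM=\MM_{q,m}(\sigma_1^2u,\sigma_1^2Q)$. By Proposition \ref{simple}, its discriminant on $\cF_d$ is a nonzero element of $\C[[\eta,m]]$.

Each critical point $x$ of $\WW$ is nondegenerate, so it deforms holomorphically to a point of $\cX$ over $(\eta,V_m)$. By Proposition \ref{extend} and \eqref{eig}, the vector $\psi(x)$ deforms to an eigenvector $\psi(x;\eta,m)$ of $\MM$, holomorphic at $\eta=m=0$.

For $f\in\cF_d$, insert $f$ at one of the three relative fibers in the deformed theory. We obtain an operator over $\C[[\eta,m]]$ which specializes to $f\star$. It commutes with $\MM$ by Lemma \ref{hodge}, since a point condition can be degenerated onto a tube at either of the other two fibers. As $\MM$ has simple spectrum, this operator preserves the line spanned by $\psi(x;\eta,m)$. Setting $\eta=m=0$, we find that $f\star\psi(x)$ is a multiple of $\psi(x)$. Pairing with the unit $\vv_d$ identifies the multiple:
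\[
f\star\psi(x)=\Phi(f)(x)\,\psi(x).
\]
Hence $\Phi$ is an isomorphism of Frobenius algebras from $(\cF_d,\star)$ to $J_d$ with the trace $u^{-d}\Res_d$. In particular, $\Phi(\mathsf H)=u^d\Hess$.

By \eqref{coh}, pairing with $\sum_d\mathsf w_d(E)$ substitutes $b_1=1/u$, $b_k=0$ for $k>1$, and $a_k=(-1)^{k-1}/(kuE^k)$. Then $h_1=1/(uE)$ and $h_k=0$ for $k>1$. Only the partition into singletons survives in \eqref{psi}, so
\[
\Phi\big(\mathsf w_d(E)\big)=\det(1+Y/E).
\]
Applying $\Phi$ to \eqref{tqft} completes the proof. \qed

\section{Further directions}

Two questions are not settled here. First, we proved simplicity of the spectrum only after deformation. We do not know whether $\MM_S$ itself has simple spectrum on every $\cF_d$ for generic $u$.

Second, the operators of descendent and tangency conditions proposed in \cite[Section 9]{CP} are given by insertions on a tube, so they commute with $\star$. By the proof of Theorem \ref{T2}, they are diagonal in the basis $\psi(x)$. It would be interesting to write their eigenvalues as explicit functions on $\cC$, in analogy with the completed cycles of Hurwitz theory.

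\begin{thebibliography}{99}

\bibitem{AO} M. Aganagic and A. Okounkov, {\em Quasimap counts and Bethe eigenfunctions}, Mosc. Math. J. {\bf 17} (2017).

\bibitem{BG} F. Block and L. G\"ottsche, {\em Fock spaces and refined Severi degrees}, arXiv:1409.4868.

\bibitem{Bl} T. Blomme, {\em Floor diagrams and enumerative invariants of line bundles over an elliptic curve}, arXiv:2112.05439.

\bibitem{Bo} P. Bousseau, {\em Refined floor diagrams from higher genus and lambda classes}, Selecta Math. {\bf 27} (2021).

\bibitem{Br} E. Brugall\'e, {\em Floor diagrams relative to a conic, and GW--W invariants of del Pezzo surfaces}, Adv. Math. {\bf 279} (2015).

\bibitem{BP} J. Bryan and R. Pandharipande, {\em The local Gromov--Witten theory of curves}, J. Amer. Math. Soc. {\bf 21} (2008).

\bibitem{CH} L. Caporaso and J. Harris, {\em Counting plane curves of any genus}, Invent. Math. {\bf 131} (1998).

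\bibitem{CJMR} R. Cavalieri, P. Johnson, H. Markwig and D. Ranganathan, {\em Counting curves on Hirzebruch surfaces: tropical geometry and the Fock space}, arXiv:1706.05401.

\bibitem{C} Y. Cooper, {\em A Fock space approach to Severi degrees of Hirzebruch surfaces}, arXiv:1709.01159.

\bibitem{CP} Y. Cooper and R. Pandharipande, {\em A Fock space approach to Severi degrees}, arXiv:1210.8062.

\bibitem{DG} J. J. Duistermaat and F. A. Gr\"unbaum, {\em Differential equations in the spectral parameter}, Comm. Math. Phys. {\bf 103} (1986).

\bibitem{EG} P. Etingof and V. Ginzburg, {\em Symplectic reflection algebras, Calogero--Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. {\bf 147} (2002).

\bibitem{FS} B. Feigin and A. Stoyanovsky, {\em Quasi-particles models for the representations of Lie algebras and geometry of flag manifold}, arXiv:hep-th/9308079.

\bibitem{FV} G. Felder and A. P. Veselov, {\em Harmonic locus and Calogero--Moser spaces}, with an appendix by N. Nekrasov, arXiv:2404.18471.

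\bibitem{GH} P. Griffiths and J. Harris, {\em Principles of algebraic geometry}, Wiley, 1978.

\bibitem{Hu} J. Hu, {\em Gromov--Witten invariants of blow-ups along points and curves}, Math. Z. {\bf 233} (2000).

\bibitem{Li} J. Li, {\em A degeneration formula of GW-invariants}, J. Differential Geom. {\bf 60} (2002).

\bibitem{MTV} E. Mukhin, V. Tarasov and A. Varchenko, {\em Bethe algebra of the $\mathfrak{gl}_{N+1}$ Gaudin model and algebra of functions on the critical set of the master function}, arXiv:0910.4690.

\bibitem{N} A. Negu\c{t}, {\em The shuffle algebra revisited}, Int. Math. Res. Not. (2014).

\bibitem{Pa} B. Parker, {\em Tropical enumeration of curves in blowups of the projective plane}, arXiv:1411.5722.

\bibitem{Vak} R. Vakil, {\em Counting curves on rational surfaces}, Manuscripta Math. {\bf 102} (2000).

\bibitem{Var} A. Varchenko, {\em Bethe ansatz for arrangements of hyperplanes and the Gaudin model}, arXiv:math/0408001.

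\bibitem{W} G. Wilson, {\em Collisions of Calogero--Moser particles and an adelic Grassmannian}, Invent. Math. {\bf 133} (1998).

\end{thebibliography}

\end{document}
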